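\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\pl}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\cc}{\mathrm{c.c.}}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}

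\begin{document}

\title[Modulated water waves on the Davey--Stewartson time scale]{Interaction of modulated gravity water waves of finite depth on the Davey--Stewartson time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gravity water waves over a flat bottom in one or two horizontal dimensions, starting from a sum of finitely many modulated plane waves of steepness $\ep$. We prove that the solution exists up to time $T_0/\ep^2$, where $[0,T_0]$ is any interval of existence for the Davey--Stewartson systems of the individual waves. On this interval it differs from the superposition of the Davey--Stewartson approximations by $O(\ep^2)$ in $L^\infty$, which is the optimal order. We impose no non-resonance condition, and the envelopes need not be small or lie in weighted spaces.
\end{abstract}
\maketitle

\section{Introduction}

Modulation equations describe the slow evolution of the envelope of a wave train. Their derivation is a formal computation. To justify them, one has to show that the solution of the original problem exists, and stays close to the approximation, for as long as the envelope needs to change its shape. For water waves of steepness $\ep$ this time is of order $1/\ep^2$.

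We consider gravity waves over a flat bottom in $d=1,2$ horizontal dimensions. By scaling we take the depth and the gravity equal to $1$. The surface elevation $\zeta$ and the trace $\psi$ of the velocity potential satisfy
\begin{equation}\label{ww}
\pl_t\zeta=\G[\zeta]\psi,\qquad
\pl_t\psi=-\zeta-\frac12|\nabla\psi|^2+\frac{(\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi)^2}{2(1+|\nabla\zeta|^2)} .
\end{equation}
Here $\G[\zeta]\psi=(\pl_z\Psi-\nabla\zeta\cdot\nabla\Psi)|_{z=\zeta}$, where $\Psi$ is harmonic in $-1<z<\zeta$, equals $\psi$ at the surface, and satisfies $\pl_z\Psi=0$ at the bottom. We have $\G[0]=\om(D)^2$ with the dispersion function
\[
\om(\xi)=\sqrt{|\xi|\tanh|\xi|}.
\]

Giannoulis \cite{G} studied three modulated waves without cubic resonances on the hyperbolic time scale. His Theorem 4.2 justifies the transport equations for the envelopes, together with their first corrections, for $t\le T_*/\ep$ and some $T_*>0$, with an error of order $\ep^{3-d/2}$ in Sobolev norms. He points out that the stability theory of \cite{ASL,L}, on which the proof rests, does not reach times of order $1/\ep^2$.

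On that longer scale one expects the nonlinear Schr\"odinger equation or, for $d=2$ and finite depth, the Davey--Stewartson system \cite{DS}. For a single wave and $d=1$, the justification was given in \cite{TW,IT} for infinite depth and in \cite{DSW,Du} for finite depth. For $d=2$ and infinite depth, Totz \cite{T} treated a single wave with an envelope in a weighted space, with an error $O(\ep^{2-\iota})$ for every $\iota>0$. For $d=2$ and finite depth we know only of the consistency result of Craig, Schanz and Sulem \cite{CSS}. The Davey--Stewartson approximation has been justified for semilinear hyperbolic systems \cite{CL}, and superposition principles for wave packets are known for semilinear models \cite{BF}. Long-time existence in finite depth is known for small data when $d=1$ \cite{HIT} and for small localized data when $d=2$ \cite{Wa}. For $d=2$, however, a modulated wave has an $L^2$-norm of order one.

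In this article we justify the modulation approximation on the time scale $1/\ep^2$, in both dimensions and for any finite number of waves. We first fix the setting.

\begin{notation}\label{not}\rm
(1) We use the real unknown $U=(\zeta,\om(D)\psi)$ and the Wiener norms $|f|_{\W^k}=\int\jb\xi^k|\hat f|\,d\xi$. These control $k$ derivatives in $L^\infty$.

(2) Let $\xi_j\in\R^d\setminus\{0\}$, $j\in J$, be finitely many distinct wave vectors. We put $\om_j=\om(\xi_j)$, $c_j=\nabla\om(\xi_j)$, $\ee_j=\ee^{\ii(\xi_j\cdot X-\om_jt)}$, $y_j=\tanh^2|\xi_j|$ and
\[
\beta_j=|\xi_j|^2-\om_j^4,\quad b_j=\xi_j+\frac{\beta_j}{2\om_j}c_j,\quad
\gamma_j=\frac{|\xi_j|^4(9-10y_j+9y_j^2)}{4\om_jy_j}-\frac{\beta_j^2}{2\om_j}.
\]

(3) With $\mathcal H_\om$ the Hessian of $\om$, the Davey--Stewartson system of the $j$-th wave is
\begin{equation}\label{DS}
\begin{cases}
\ii\pl_\tau A_j+\frac12\nabla\cdot\mathcal H_\om(\xi_j)\nabla A_j=(\gamma_j|A_j|^2+b_j\cdot\nabla\varphi_j)A_j,\\
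\big(\Delta-(c_j\cdot\nabla)^2\big)\varphi_j=-2\om_j\,b_j\cdot\nabla|A_j|^2 .
\end{cases}
\end{equation}
Since $|c_j|<1$, the field $\nabla\varphi_j$ is a bounded Fourier multiplier applied to $|A_j|^2$. Thus \eqref{DS} is locally well posed in $H^m$ for $m>d/2$. For $d=1$ it is the cubic Schr\"odinger equation. We fix $N\in\mathbb N_0$ and solutions $A_j\in C([0,T_0];H^{N+7})$.

(4) With $h_j=c_j\cdot\nabla\varphi_j-\beta_j|A_j|^2$, the approximation $U_a=(\zeta_a,\om(D)\psi_a)$ is
\[
\zeta_a=\sum_j\big(\ep(\ii\om_jA_j\ee_j+\cc)+\ep^2h_j\big),\qquad
\psi_a=\sum_j\ep\big((A_j\ee_j+\cc)+\varphi_j\big).
\]
The functions $A_j,h_j,\varphi_j$ are evaluated at $(\ep^2t,\ep(X-c_jt))$.

(5) Very long waves shift the phases of the $A_j$. To measure this effect we take a parameter $1\le\ell\le|\log\ep|$ and set
\[
|f|_k=\int\varrho(\xi)\jb\xi^k|\hat f(\xi)|\,d\xi,\qquad
\varrho(\xi)=1+\frac{\ep}{\ell(|\xi|+\ep^2)} .
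\]
The $L^2$-norm is always written $|\cdot|_{L^2}$.
\end{notation}

Our main result is Theorem \ref{main}. It states that if $U^0$ is bounded in a high Sobolev norm and $|U^0-U_a(0)|_N=O(\ep^2)$, then the solution with data $U^0$ exists up to time $T_0/\ep^2$ and
\[
\sup_{0\le t\le T_0/\ep^2}|U(t)-U_a(t)|_{\W^N}\le C\ell\ep^2 .
\]
For smooth envelopes and $U^0=U_a(0)$ one can take $\ell=1$. Further admissible data are listed in Remark 4.1. The equations \eqref{DS} for different $j$ are decoupled, even if the $\xi_j$ take part in four-wave resonances. The reason is that distinct waves have distinct group velocities.

Three-wave resonances do not occur. We need this classical fact (see \cite[Remark 1.1]{G}) in a quantitative form.

\begin{lemma}\label{res}
As a function of $x=|\xi|$, $\om$ is increasing and strictly concave, with $\om'(0)=1$. If three vectors with lengths $x_1\le x_2\le x_3$ have sum zero, then for all signs
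\[
|\pm\om(x_1)\pm\om(x_2)\pm\om(x_3)|\ge c\min(1,x_1)\min(1,x_3)^2 .
\]
\end{lemma}

\begin{proof}
With $g=\om^2$, $T=\tanh x$ and $S=1-T^2$ we have $g'^2-2gg''=(T-xS)^2+4x^2ST^2>0$. Hence $\om''<0$. Since $x_3\le x_1+x_2$, the left-hand side of the claim is at least
\[
\int_0^{x_1}\big(\om'(x)-\om'(x_2+x)\big)dx\ge\tfrac12\min(1,x_1)\big(\om'(\bar x/2)-\om'(\bar x)\big),\qquad \bar x=\min(1,x_2).
\]
Now use $\om'(x)=1-x^2/2+O(x^4)$ and $x_2\ge x_3/2$.
\end{proof}

The article is organized as follows. In Section \ref{S2} we expand \eqref{ww} in multilinear operators and prove an energy estimate whose growth rate is the square of a Wiener norm of $U$. In Section \ref{S3} we derive \eqref{DS} and estimate the interaction of different waves. In Section \ref{S4} we bound the error in Wiener norms. There every term that loses derivatives gains a power of $\ep$, so the loss can be recovered by interpolation with the energy estimate. We also return to the hyperbolic scale, where the restriction on $T_*$ and the loss of $\ep^{-d/2}$ in the uniform norm can be removed. The coefficients of \eqref{DS} are computed in the Appendix.

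Several of the tools are standard. The good unknown and its paradifferential use come from \cite{L,AM}. Normal form corrections of the energy were used for water waves in \cite{HIT,T,Z}, among others. The combination of a high-order energy bound with a lower-order estimate that loses derivatives follows \cite{GMS}. A weight at small wave numbers appears in \cite{DSW}. Wiener norms and the mismatch of group velocities are used in \cite{BF}.

\section{Expansion of the equations and energy estimates}\label{S2}

Throughout, $k$ denotes an absolute integer, which is enlarged finitely many times. It never depends on $N$ or on the Sobolev index $s$. We write $\om$ for $\om(D)$.

A \emph{series} is a sum $\sum_nF_n(U,\dots,U)$ of $n$-linear Fourier multipliers whose symbols are bounded by $C^{n+1}\prod_i\jb{\eta_i}^k$, where the $\eta_i$ are the input frequencies. An \emph{operator series of order $m$} is a sum $P=\sum_{n\ge0}P_n$ of the following kind. The term $P_nf$ is a multiplier acting on $n$ copies of $U$, with frequencies $\eta_i$, and on $f$, with frequency $\xi$. Its symbol satisfies
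\begin{equation}\label{symb}
|\pl_\xi^\beta p_n|\le C_\beta^{n+1}\jb\xi^{m-|\beta|}\prod_i\jb{\eta_i}^k
\end{equation}
everywhere for $\beta=0$, and in the region $|\xi|\ge2(1+\sum|\eta_i|)$ for all $\beta$. We call $n$ the degree. Symbols may take values in operators between Hilbert spaces. All these sums converge when $|U|_{\W^k}$ is small.

By Leibniz' rule and Peetre's inequality, orders add under composition. For the same reason we may substitute a series without constant term for one argument $U$, and form convergent power series in an operator series of order $0$ with $P_0=0$. The commutator of two scalar operator series of orders $m,m'$ has order $m+m'-1$. Inside the above region this follows from the mean value theorem. Outside it we have $\jb\xi\le C^{n+1}\prod\jb{\eta_i}$, so it suffices to enlarge $k$.

\begin{lemma}\label{DN}
$\G[\zeta]=\om\Z\om$, where $\Z$ is a scalar self-adjoint operator series of order $0$ with $\Z_0=1$.
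\end{lemma}

\begin{proof}
We flatten the domain by $z\mapsto z+(1+z)\zeta$, $-1<z<0$. The Dirichlet integral becomes $\int(1+Q)\nabla_{X,z}v\cdot\nabla_{X,z}v$, with
\[
Q=\begin{pmatrix}\zeta\,\mathrm{Id}&-(1+z)\nabla\zeta\\-(1+z)\nabla\zeta^T&\dfrac{(1+z)^2|\nabla\zeta|^2-\zeta}{1+\zeta}\end{pmatrix}.
\]
Let $\Pi$ be the orthogonal projection onto gradients of functions that vanish at $z=0$. Let $v$ be the transformed potential and $v_0$ the potential for $\zeta=0$. Then $\Pi(1+Q)\nabla v=0$, $\Pi\nabla v_0=0$ and $\Pi(\nabla v-\nabla v_0)=\nabla v-\nabla v_0$. Hence $\nabla v=(1+\Pi Q)^{-1}\nabla v_0$.

Moreover $\nabla v_0=\mathbf n(D)\om\psi$, where
\[
\mathbf n(\xi)=\frac1{\om(\xi)}(\ii\xi,\pl_z)\frac{\cosh(|\xi|(z+1))}{\cosh|\xi|}
\]
is a unit vector in $\mathfrak h=L^2(-1,0)^{d+1}$. Green's formula, tested with the flat extension of a second function, gives
\[
\Z=1+\mathbf n(D)^*Q(1+\Pi Q)^{-1}\mathbf n(D).
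\]

The operator $\Pi$ is the multiplier with symbol $\Pi(\xi)=D_\xi(D_\xi^*D_\xi)^{-1}D_\xi^*$, where $D_\xi=(\ii\xi,\pl_z)$ acts on $\{f\in H^1(-1,0):f(0)=0\}$. This symbol is an orthogonal projection of $\mathfrak h$. Since $|(\pl_{\xi^i}D_\xi)f|_{\mathfrak h}\le|\xi|^{-1}|D_\xi f|_{\mathfrak h}$, its derivatives of order $\beta$ are $O(|\xi|^{-|\beta|})$. The same holds for $\mathbf n$ when $|\xi|\ge1$, by its formula. So $\mathbf n(D)$, $\Pi$ and $Q$ have order $0$, and $Q$ has no term of degree $0$.
\end{proof}

We diagonalize the linear part by $u^\pm=\zeta\pm\ii\om\psi$. A \emph{mode} is a pair $p=(\xi,\sigma)$ with $\sigma=\pm$. We write $\hat U(p)=\widehat{u^\sigma}(\xi)$, $\Omega(p)=\sigma\om(\xi)$ and $\D=\pl_t+\ii\Omega$. Since $\nabla\om^{-1}$ is bounded at low frequencies, Lemma \ref{DN} turns \eqref{ww} into
\begin{equation}\label{eq}
\D U=N(U)=\sum_{n\ge2}N_n(U,\dots,U),\qquad
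|\mathfrak n_n|\le C^n\om(\xi)\prod_i\jb{\eta_i}^k .
\end{equation}
Here $\mathfrak n_n$ is the symmetric symbol of $N_n$ and $\xi=\sum\eta_i$. We call $\om(\xi)$ the \emph{output factor}. We also write the equation as $\pl_tU=F(U)$. For small $|U|_{\W^k}$ we have $|F(U)|_{H^s}\le C_s|U|_{H^{s+k}}$.

For a multiplier $M$ with output mode $p$ and input modes $p_i'$, put $\Phi=\Omega(p)-\sum\Omega(p_i')$. Let $M^\Phi$ be the multiplier whose symbol is that of $M$ divided by $\ii\Phi$. Then
\begin{equation}\label{ibp}
\D M^\Phi(F_1,\dots,F_n)=M(F_1,\dots,F_n)+\sum_iM^\Phi(F_1,\dots,\D F_i,\dots,F_n).
\end{equation}

The following quantities are series, once time derivatives are eliminated by the equation:
\[
B=\frac{\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\qquad V=\nabla\psi-B\nabla\zeta,\qquad \fa=1+\pl_tB+V\cdot\nabla B .
\]

We use three known facts from \cite{L}.
\begin{enumerate}
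\item The energy $H=|\zeta|_{L^2}^2+(\G[\zeta]\psi,\psi)$ is conserved.
\item The derivative of $\G[\zeta]\psi$ in the direction $\dot\zeta$ is $-\G[\zeta](B\dot\zeta)-\nabla\cdot(V\dot\zeta)$ \cite[Theorem 3.21]{L}.
\item Let $N_0\ge5$ be an integer. Data $U^0\in H^{N_0+2}$ with $1+\zeta^0\ge\frac12$ and $\fa\ge\frac12$ give a unique local solution, bounded in $H^{N_0-1}$. Its existence time is bounded below in terms of $|U^0|_{H^{N_0+2}}$ \cite[Theorem 4.16]{L}.
\end{enumerate}
We fix a large absolute $N_0$ and mean by a solution one of this class.

\begin{theorem}\label{energy}
There is an absolute integer $k_0$ such that for every $s\ge N_0+2$ there are $c_s,C_s>0$ with the following property. Let $U$ be a solution on $[0,T)$, $T<\infty$, with $U(0)\in H^{s+1}$ and $|U(t)|_{\W^{k_0}}\le\lambda\le c_s$. Then
\[
|U(t)|_{H^s}\le C_s\ee^{C_s\lambda^2t}|U(0)|_{H^{s+1}},\qquad 0\le t<T,
\]
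and the solution continues beyond $T$.
\end{theorem}

\begin{proof}
The continuation follows from the estimate and fact (3). To prove the estimate we use the bounded increasing weights $\sm(\xi)=(\jb\xi/\jb{\nu\xi})^{s+1/2}$, $0<\nu\le1$. Uniformly in $\nu$ they satisfy $|\pl^\beta\sm|\lesssim\sm\jb\xi^{-|\beta|}$, and $\sm(x\xi)\le x^{s+1/2}\sm(\xi)$ for $x\ge1$. All constants below are independent of $\nu$.

\emph{Step 1: the linearized equation.} By fact (2), the linearization of \eqref{ww}, written for $\phi=\dot\psi-B\dot\zeta$, is
\[
\pl_t\dot\zeta+\nabla\cdot(V\dot\zeta)=\G[\zeta]\phi,\qquad \pl_t\phi+V\cdot\nabla\phi+\fa\dot\zeta=0 .
\]
Put $\M\dot U=(\fa^{1/2}\dot\zeta,\Z^{1/2}\om\phi)$ and $\Gamma=\fa^{1/2}\om\Z^{1/2}$. We obtain
\begin{equation}\label{conj}
\pl_t\M+\M\,dF(U)=L\M,\qquad L=S+\operatorname{diag}(K^1,K^2),
\end{equation}
where, with $Y=\frac12(V\cdot\nabla+\nabla\cdot V)$,
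\begin{align*}
S&=-Y+\begin{pmatrix}0&\Gamma\\-\Gamma^*&0\end{pmatrix},\\
K^1&=(\pl_t\fa^{1/2})\fa^{-1/2}+Y-\fa^{1/2}\,\nabla\cdot V\fa^{-1/2},\\
K^2&=(\pl_t\Z^{1/2})\Z^{-1/2}+Y-\Z^{1/2}\om V\cdot\nabla\om^{-1}\Z^{-1/2}.
\end{align*}
The operator $S$ is skew-adjoint of order $1$. By the commutator rule, $K^1$, $K^2$ and $\Gamma-\Gamma^*$ have order $0$.

The $K^i$ have no term of degree $0$. Their terms of degree $1$ are
\[
\tfrac12\pl_t\fa_1-\tfrac12\Delta\psi\qquad\text{and}\qquad
\tfrac12\pl_t\Z_1+\tfrac12\Delta\psi-[\om,\nabla\psi]\cdot\nabla\om^{-1},
\]
with $\pl_t$ taken along the linear flow. So in the region $|\xi|\ge2(1+|\eta_1|)$ their symbols satisfy \eqref{symb} with an additional factor $\min(1,|\eta_1|)$.

In the diagonal coordinates $L_0=-\ii\Omega$, and
\begin{equation}\label{Lprime}
L':=L-L_0=-Y-\ii\Gamma'\operatorname{diag}(1,-1)+(\text{order }0).
\end{equation}
Here $\Gamma'=\frac12(\Gamma+\Gamma^*)-\om$ is scalar, self-adjoint and of order $\frac12$. None of the three terms has a part of degree $0$.

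\emph{Step 2: paralinearization.} For an operator series $P$, let $T_P$ be obtained by restricting the symbols of degree $n\ge1$ to $\sum\jb{\eta_i}\le|\xi|/10$. Consider the series
\[
\cR=\pl_t(T_\M U)-T_LT_\M U=\sum_{n\ge2}\cR_n .
\]
Call an input frequency $\eta_1$ \emph{dominant} if $\sum_{i\ne1}\jb{\eta_i}\le|\eta_1|/20$. If a dominant frequency enters a coefficient of $T_\M$ or $T_L$, the corresponding cutoff vanishes. If it does not, all cutoffs equal $1$. So the symmetrized symbol of $\cR_n$ is then a multiple of the symbol of $\pl_t\M+\M\,dF-L\M$, which is zero by \eqref{conj}.

On the support of the symbol, the largest frequency is therefore at most $Cn$ times the bracket of the second largest. We put the largest frequency in $L^2$ and transfer a fixed number of its derivatives to the second. For $k_0$ large this gives
\begin{equation}\label{smooth}
|\sm\cR_n|_{H^1}\le C_s^n\lambda^{n-1}|\sm U|_{H^{-1}} .
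\end{equation}

If the output frequency of $\cR_2$ has length at least $50$, both inputs have length at least $1$, since otherwise one would be dominant. There $|\Phi|\ge c$ by Lemma \ref{res}. Hence $\widetilde\cR=1_{|D|\ge50}\cR_2^\Phi$ also satisfies \eqref{smooth}, with either input placed in the Wiener norm. Set $w=T_\M U-\widetilde\cR(U,U)$. The operator $\M-1$ is triangular, with diagonal entries of order $0$ and one off-diagonal entry of order $\frac12$. Thus, for small $\lambda$,
\begin{equation}\label{equiv}
|\sm U|_{H^{-1/2}}\lesssim|\sm w|_{L^2}\lesssim|\sm U|_{H^{1/2}},\qquad |1_{|D|\le100}w|_{L^2}\lesssim|U|_{L^2}.
\end{equation}
By \eqref{ibp}, $\D w=T_{L'}w+\cR'$, where
\[
\cR'=1_{|D|<50}\cR_2+\sum_{n\ge3}\cR_n-2\widetilde\cR(N(U),U)+T_{L'}\widetilde\cR(U,U).
\]
Let $\sm_0=\chi\sm$, where $\chi$ is smooth and radial, vanishes for $|\xi|\le50$, and equals $1$ for $|\xi|\ge100$. Then
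\begin{equation}\label{Rprime}
|\sm\cR'|_{L^2}\lesssim\lambda|\sm w|_{L^2},\qquad |\sm_0\cR'|_{L^2}\lesssim\lambda^2|\sm w|_{L^2}.
\end{equation}

\emph{Step 3: correction of the energy.} We say that an operator has order $\sm^2$ if its symbols are supported in $\sum\jb{\eta_i}\le|\xi|/2$ and bounded by $C_s^n\sm(\xi)^2\prod\jb{\eta_i}^k$. If its terms have degree at least $j$, its quadratic form is $O(\lambda^j|\sm w|_{L^2}^2)$, by Young's inequality.

In the compositions below all cutoffs equal $1$ for $\sum\jb{\eta_i}\le|\xi|/20$, and the commutator rule applies there. In the rest of the support, a fixed power of $\jb\xi$ can be absorbed by enlarging $k$. Since all frequencies at which $\sm$ is evaluated are comparable, $k$ does not depend on $s$.

As $S$ is skew-adjoint, $\sm_0^2T_{L'}+T_{L'}^*\sm_0^2$ has order $\sm^2$. Let $\cC(U)$ be its term of degree $1$. By \eqref{Rprime},
\[
\frac d{dt}|\sm_0w|_{L^2}^2=(\cC(U)w,w)+O(\lambda^2|\sm w|_{L^2}^2).
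\]
Where the cutoffs equal $1$, the operator $\cC(U)$ consists of $[\sm_0^2,S_1]$ and of $\sm_0^2$ composed with the degree-one parts of the $K^i$ and their adjoints. Its symbol therefore has the additional factor $\min(1,|\eta_1|)$, and so does its $\xi$-gradient. Note that $|\eta_1|\le1$ occurs only in this region, because of the factor $\chi$.

By Lemma \ref{res}, $|\Phi|\gtrsim\min(1,|\eta_1|)$ on the support. In the diagonal entries $|\nabla_\xi\Phi|\lesssim|\eta_1|\jb\xi^{-3/2}$. In the off-diagonal entries $|\Phi|\gtrsim\jb\xi^{1/2}$ and $|\nabla_\xi\Phi|\lesssim\jb\xi^{-1/2}$. Hence $\Q=\cC^\Phi$ has order $\sm^2$, and its off-diagonal entries gain $\jb\xi^{-1/2}$. For $\jb{\eta_1}\le|\xi|/20$, one $\xi$-derivative of its symbol gains $\jb\xi^{-1}$.

It follows from \eqref{Lprime} that $\Q T_{L'}+T_{L'}^*\Q$ has order $\sm^2$ and degree at least $2$. Indeed, $Y$ is scalar and skew-adjoint, so it enters through a commutator. The same is true for $\Gamma'$ and the diagonal part of $\Q$. The product of $\Gamma'$ with the off-diagonal part has order $\sm^2$ already. By \eqref{ibp} and \eqref{Rprime},
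\[
\frac d{dt}(\Q(U)w,w)=(\cC(U)w,w)+O(\lambda^2|\sm w|_{L^2}^2).
\]

Now $H\approx|U|_{L^2}^2$ by Lemma \ref{DN}. So, by \eqref{equiv}, the quantity
\[
\mathcal E=|\sm_0w|_{L^2}^2-\operatorname{Re}(\Q(U)w,w)+H
\]
is equivalent to $|\sm w|_{L^2}^2+|U|_{L^2}^2$, and $\mathcal E'\le C_s\lambda^2\mathcal E$. We apply Gronwall's lemma and \eqref{equiv}, and let $\nu\to0$.
\end{proof}

\noindent{\sc Remark 2.1.} By Sobolev embedding, data of size $\ep$ in $H^{s+1}$ have a lifespan of at least $c/\ep^2$. For $d=1$ this is due to \cite{HIT}. We claim no priority for this corollary when $d=2$; in particular we have not compared it with the recent preprint \cite{FM}. What we need below is that only the Wiener norm has to be small.\hfill$\square$

\section{Derivation of the modulation equations and interaction estimates}\label{S3}

On an interval $[0,T]$ with $T\le T_0/\ep^2$ we use the norms
\[
\|F\|_k=\int\varrho(\xi)\jb\xi^k\sup_{t}|\hat F(t,\xi)|\,d\xi,\qquad
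\tn F_k=\int_0^T|F(t)|_k\,dt\le T_0\ep^{-2}\|F\|_k .
\]
The Duhamel integral $\I F=\int_0^t\ee^{-\ii(t-t')\Omega}F(t')\,dt'$ satisfies $\|\I F\|_k\le\tn F_k$. We note that
\begin{equation}\label{wt}
\varrho\le2/\ep,\qquad \om\varrho\le\om+\ep .
\end{equation}
In particular, an output factor makes the weight $\varrho$ harmless.

For a mode $p=(\xi,\sigma)$ with $\xi\neq0$, let $-p=(-\xi,-\sigma)$ and $c(p)=\sigma\nabla\om(\xi)$. By strict concavity, $c(p)=c(p')$ if and only if $p'=\pm p$.

The \emph{carriers} are the modes $q=\pm p_j$, where $p_j=(\xi_j,+)$. We write $\xi_q$ for the frequency of a mode $q$. Choose $r_0>0$ such that distinct sums of at most three vectors $\pm\xi_j$, including the empty sum, have distance at least $4r_0$. Let $\cN_j$ be the set of modes that have the sign of $\pm p_j$ and lie within $r_0$ of it. Let $r\le r_0/10$ be a small constant, fixed in the proofs below.

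Let $\tilde A_j$ be $A_j$ with its spectrum restricted to $|\kappa|\le r/\ep$. We put $U_0=\sum_qU_0^q$. Here $U_0^{p_j}$ has only a $+$ component, equal to $2\ii\om_j\ep\tilde A_j\ee_j$, and $U_0^{-p_j}$ has the complex conjugate as its $-$ component. Since $\pl_\tau A_j\in C([0,T_0];H^5)$, there is a function $\alpha\ge0$, independent of $\ep$, with $\jb\kappa^5\alpha\in L^2$ and
\begin{equation}\label{maj}
\sup_t|\hat U_0^q|+\int_0^{T_0/\ep^2}|\widehat{\D U_0^q}|\,dt\le\ep^{1-d}\alpha(\kappa)\qquad\text{at }\xi=\xi_q+\ep\kappa .
\end{equation}

We define
\[
U_1=N_2^\Phi(U_0,U_0),\qquad 2N_2(U_0,U_1)+N_3(U_0,U_0,U_0)=C_{\rm s}+C_\times .
\]
The self-interaction $C_{\rm s}$ collects the terms whose inputs are $q,q,-q$, in any order, and whose output has the sign of $q$. All other terms form $C_\times$. By Lemma \ref{res}, $|\Phi|\gtrsim\min(1,|\xi|)$ in $U_1$. Because of the output factor, the symbol of $U_1$ is bounded.

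\begin{proposition}\label{cons}
For every $k$ and all $t\le T_0/\ep^2$,
\[
|U_a(t)-U_0(t)-U_1(t)|_N+\tn{C_{\rm s}-\D U_0}_k+\tn{N_2^\Phi(\D U_0,U_0)}_k\le C_k\ep^2 .
\]
Moreover, consider three carriers $q_i$ with $\sum\xi_{q_i}\ne0$, and input frequencies $\xi_{q_i}+\ep\kappa_i$. The symbol of $C_{\rm s}+C_\times$ then has the form
\begin{equation}\label{cubsym}
\mu_0+\sum_{q_i=-q_l}\mu_{il}(\kappa_i+\kappa_l)+O\Big(\ep\sum|\kappa_i|\Big),
\end{equation}
where $\mu_0$ is constant and the $\mu_{il}$ are even, homogeneous of degree $0$, and smooth away from $0$.
\end{proposition}

\begin{proof}
The symbols of $N_2$ and $N_3$ are built from polynomials, from the smooth function $\om^2$, and from $\om^{\pm1}$ at the input and output frequencies; see the Appendix. Write $|\kappa|=\sum|\kappa_i|$. If $\xi_{q_1}+\xi_{q_2}\ne0$, the symbol of $U_1$ is constant up to $O(\ep|\kappa|)$. If $\xi_{q_1}+\xi_{q_2}=0$ but $q_1\ne-q_2$, then $|\Phi|\gtrsim1$ and the symbol is $O(\ep|\kappa|)$.

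If $q_1=-q_2=\pm p_j$, then $\Phi=\sigma|\xi|-c_j\cdot\xi+O(\ep|\kappa||\xi|)$ and $|\Phi|\gtrsim|\xi|$. Up to an error of the same size, the numerator is the symbol of the source terms in
\begin{equation}\label{mean}
\pl_t\zeta+\Delta\psi=-2\om_j\xi_j\cdot\nabla|\ep A_j|^2,\qquad \pl_t\psi+\zeta=-\beta_j|\ep A_j|^2 .
\end{equation}
Up to $O(\ep|\kappa|)$ in the symbol, this part of $U_1$ is therefore the solution of \eqref{mean} that travels with velocity $c_j$. That solution is $(\ep^2h_j,\ep\varphi_j)$.

The error in $U_1$ is $O(\ep^3)$ in $\W^0$, and the truncation of the $A_j$ contributes less. So $U_a-U_0-U_1$ is $O(\ep^3)$ in $\W^0$ on $|\xi|\le r_0$, and it is $O(\ep^2)$ in $\W^N$ elsewhere. With \eqref{wt} this gives the first bound. The multipliers taking $|A_j|^2$ to $h_j$ and $\nabla\varphi_j$ are even, so we also obtain \eqref{cubsym}.

Put $\Theta_j=\gamma_j|A_j|^2+b_j\cdot\nabla\varphi_j$. The leading terms of \eqref{cubsym} for $C_{\rm s}$ are computed in the Appendix. They show that, near $p_j$,
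\[
C_{\rm s}=2\ii\om_j\ep^3(-\ii\Theta_jA_j)\ee_j+O(\ep^4)\qquad\text{in }\W^0 .
\]
By \eqref{DS} and Taylor's formula for $\om$, the same holds for $\D U_0$. This gives the second bound.

For $|\xi|\ge r_0$ the third bound follows from \eqref{maj}. For $|\xi|\le r_0$, the leading symbol of $N_2^\Phi$ on the pair $p_j,-p_j$ depends only on the output frequency. It therefore acts on $2\operatorname{Re}(\overline{A_j}(-\ii\Theta_jA_j))$, which vanishes because $\Theta_j$ is real. What remains is $O(\ep^5)$ in $\W^0$, and \eqref{wt} applies.
\end{proof}

The next lemma shows that a packet acts only weakly on modes that move with another velocity.

\begin{lemma}\label{trans}
Let $q=\pm p_j$ and let $r$ be small.

\emph{(1)} Fix $\xi'\in\R^d$ and a sign $\sigma$. For $|\kappa|\le r/\ep$, let $p'$ be the mode with the sign of $q$ and frequency $\xi_q+\ep\kappa$, and let $p=(\xi'+\xi_q+\ep\kappa,\sigma)$. Then for measurable $f\ge0$, uniformly in $\xi'$,
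\[
\int_{p\notin\cN_j}f\big(\Omega(p)-\Omega(p')\big)\jb\kappa^{-2}\,d\kappa\le C\ep^{-1}\int_\R f .
\]

\emph{(2)} Let the time-independent symbol $\mu$ of $M$ vanish for outputs in $\cN_j$, and assume $\varrho(\xi)|\mu|\le\prod_{i\ge2}\jb{\eta_i}^k$. Then
\[
\|\I M(U_0^q,F_2,\dots,F_n)\|_m\le C_m\,\ep^{-5/3}\cdot\ep\prod_{i\ge2}\|F_i\|_{m+k}.
\]
\end{lemma}

\begin{proof}
(1) We have $|c(p)|\to1$ as $\xi\to0$, $c(p)\to0$ as $|\xi|\to\infty$, and $0<|c_j|<1$. Hence the complement of $\cN_j$ is covered by finitely many convex sets, on each of which $e\cdot(c(p)-c_j)\ge2c_0>0$ for some unit vector $e$. One can take small narrow sectors at the origin, small balls and distant half-spaces.

Choose $r$ so small that $|c(p')-c_j|\le c_0$. In each set, along lines parallel to $e$, the argument of $f$ has $\kappa$-derivative at least $\ep c_0$. We change variables on these lines. If $d=2$, we integrate $\jb\kappa^{-2}$ in the remaining direction.

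(2) Fix the output sign and the modes of $F_2,\dots,F_n$. Let $f(t)$ be the product of the corresponding Fourier transforms, normalized so that $|f|\le1$. Put
\[
f^*(\nu)=\sup_{t\le T}\Big|\int_0^t\ee^{\ii\nu t'}f(t')\,dt'\Big| .
\]
Divide $[0,T]$ into about $\ep^{-1/3}$ equal intervals. Let $f^{**}$ be the sum of the moduli of the integrals over these intervals. Then $f^*\le f^{**}+C\ep^{-5/3}$, and Plancherel's theorem gives $|f^{**}|_{L^2}\le C\ep^{-7/6}$.

By \eqref{maj}, the supremum and the total variation in $t$ of $\ee^{\ii t\Omega}\hat U_0^q$ are bounded by $\ep^{1-d}\alpha$. We integrate by parts in time, and then use the Cauchy--Schwarz inequality and (1). The contribution of the fixed modes is at most a constant times
\[
\ep\int_{p\notin\cN_j}\alpha(\kappa)f^*\big(\Omega(p)-\Omega(p')\big)\,d\kappa\lesssim\ep\big(\ep^{-1/2}\ep^{-7/6}+\ep^{-5/3}\big).
\]
It remains to integrate over the fixed modes.
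\end{proof}

\begin{proposition}\label{cross}
Let $U_2=\I C_\times$. For every $k$,
\[
\sup_t|U_2(t)|_k\le C_k\ep^2,\qquad \|U_2\|_k\le C_k\ep^2|\log\ep|,\qquad \|1_{|D|\le r_0}U_2\|_k\le C_k\ep^3 .
\]
\end{proposition}

\begin{proof}
The spectrum of $U_2$ is bounded, so we may take $k=0$. Consider one term of $C_\times$, with input carriers $q_1,q_2,q_3$. Its output is centered at a mode $q$ with $\xi_q=\sum\xi_{q_i}$. By \eqref{maj} and an integration by parts in time, its contribution to $\|U_2\|_0$ is at most
\begin{equation}\label{cr1}
C\ep^3\int\frac{\alpha(\kappa_1)\alpha(\kappa_2)\alpha(\kappa_3)}{|\Phi|+\ep^2}\,d\kappa_1d\kappa_2d\kappa_3 .
\end{equation}
If $\Omega(q)\ne\sum\Omega(q_i)$, then $|\Phi|\gtrsim1$ for small $r$, and \eqref{cr1} is $O(\ep^3)$. By Lemma \ref{res} this covers the case $\xi_q=0$, which proves the third bound.

Assume now that $\Omega(q)=\sum\Omega(q_i)$. We claim that no velocity occurs three times among $c(q),c(q_1),c(q_2),c(q_3)$. Otherwise three of the modes equal $\pm q'$ for a carrier $q'$. The fourth then has frequency $l\xi_{q'}$ and $\Omega=l\Omega(q')$, with $l\in\{\pm1,\pm3\}$. Since $\om(3\xi)<3\om(\xi)$, we get $l=\pm1$. So the term belongs to $C_{\rm s}$, which is excluded.

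In particular two inputs, say $q_1$ and $q_2$, have velocities different from $c(q)$. In \eqref{cr1} we use
\[
\alpha(\kappa_1)\alpha(\kappa_2)\le\alpha(\kappa_1)^2\jb{\kappa_1}^2\jb{\kappa_2}^{-2}+\alpha(\kappa_2)^2\jb{\kappa_2}^2\jb{\kappa_1}^{-2}.
\]
We apply Lemma \ref{trans}(1) in $\kappa_2$ to the first term and in $\kappa_1$ to the second. Since $\Phi$ is bounded, \eqref{cr1} is $O(\ep^2|\log\ep|)$. This proves the second bound.

For the first bound we use \eqref{cubsym}. Its remainder contributes $O(\ep^{-2}\ep^4)$. Let $a_i$ be the truncated envelope of $q_i$, and let $e_i=c(q)-c(q_i)$. In the variables $s=\ep t$ and $Y=\ep(X-c(q)t)$, the main term has the envelope $\ep^3f(\ep s,s,Y)$. Here $f(\tau,s,\cdot)$ is the leading part of \eqref{cubsym} applied to the functions $a_i(\tau,Y+se_i)$. Its contribution to $|U_2(t)|_0$ is at most
\[
C\ep^2\int\Big|\int_0^{\ep t}\ee^{\ii\ep s\rho(\kappa)}\hat f(\ep s,s,\kappa)\,ds\Big|\,d\kappa,
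\]
where $\rho$ is real and $|\rho(\kappa)|\le C|\kappa|^2$.

We write $\ee^{\ii\tau\rho}\hat f(\tau,s,\kappa)$ as its value at $\tau=0$ plus the integral of its $\tau$-derivative, and apply Fubini's theorem. It then suffices to prove, for time-independent $a_i$ and every bounded interval $I$, that
\begin{equation}\label{cr2}
\Big|\int_If(s,\cdot)\,ds\Big|_{\W^2}\le C\prod_i|a_i|_{H^5},
\end{equation}
with $C$ independent of $I$.

Consider first the constant symbol. We use $H^4\subset\W^2$, Leibniz' rule and duality. So we must integrate, over $s$ and $Y$, a product of three $H^1$-functions and one $L^2$-function, translated by $se_1,se_2,se_3$ and $0$. By the claim above, the four factors can be split into two pairs, each consisting of factors with different velocities. For $e\ne e'$, the trace theorem on lines gives
\[
\iint|g(Y+se)\,g'(Y+se')|^2\,dY\,ds\le C|e-e'|^{-1}|g|_{H^1}^2|g'|_{L^2}^2 .
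\]
The Cauchy--Schwarz inequality then yields \eqref{cr2}.

Consider finally a term $\mu_{12}$, so that $q_1=-q_2$. Then $q=q_3$, $e_3=0$ and $e_1=e_2=:e\ne0$. If $d=1$, the even function $\mu_{12}$ is constant. If $d=2$, it is a constant plus a term of size $O(|e\cdot\kappa|/|\kappa|)$. For the latter we use $|\int_I\ee^{\ii se\cdot\kappa}ds|\le2/|e\cdot\kappa|$. Its contribution is bounded by
\[
C|a_3|_{\W^2}\int\jb\kappa^2|\kappa|^{-1}|\widehat{a_1a_2}(\kappa)|\,d\kappa .
\]
This gives \eqref{cr2}, because $a_1a_2\in L^1\cap\W^2$.
\end{proof}

\section{Justification}\label{S4}

Let $U$ be a solution on $[0,T]$, $T\le T_0/\ep^2$, and put $R=U-U_0-U_1$ and $\delta=1/24$. We first show that a rough bound for $R$ implies a sharp one in a weaker norm.

\begin{proposition}\label{apriori}
There is an absolute integer $k_1\ge k_0$ with the following property. Assume that $|R(0)|_N\le M'\ep^2$ and
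\begin{equation}\label{boot}
\|R\|_{N+k_1}\le\ep^{2-\delta}.
\end{equation}
Then, for small $\ep$ and with $C$ independent of $\ep,\ell,T$,
\[
\sup_{t\le T}|R(t)|_N\le C\ell\ep^2,\qquad \|R\|_N\le C\ep^2|\log\ep| .
\]
\end{proposition}

\begin{proof}
Each multilinear estimate below costs a fixed number of derivatives of $R$, and there are finitely many such estimates. We take $k_1$ larger than the total loss and omit the index of the norms. We write $F^\flat=1_{|D|\le\ep^{1/2}}F$ and $F^\sharp=F-F^\flat$.

\emph{Step 1: the error equation.} By \eqref{eq} and \eqref{ibp},
\begin{equation}\label{err}
\D R=2N_2(U_0,R)+N_2(R,R)+\cC R+C_\times+E,\qquad \tn E\lesssim\ep^2,
\end{equation}
where now $\cC R=2N_2(U_1,R)+3N_3(U_0,U_0,R)$. Indeed, $E$ consists of $C_{\rm s}-\D U_0-2N_2^\Phi(\D U_0,U_0)$, which is bounded in Proposition \ref{cons}, and of terms of size $O(\ep^4)$ that have an output factor. In particular $\tn{\D R}\lesssim\ep^{1-\delta}$.

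\emph{Step 2: a normal form.} Let $\K F$ be $2N_2^\Phi(U_0,F)$, restricted to frequencies $|\eta|\ge\ep^2$ of $F$ and to outputs $|\xi|\ge\ep^{7/6}$. By Lemma \ref{res}, $|\Phi|\gtrsim\min(1,|\xi|,|\eta|)$. So the symbol of $\K$ is $O(\jb\eta^k(1+|\eta|^{-1}))$.

On its support we have $\ep/|\eta|\le2\ell\varrho(\eta)$ and $\varrho(\xi)\le2\ep^{-1/6}$. Moreover $\xi$ and $\eta$ cannot both be small. Hence
\begin{equation}\label{K}
\|\K F^\flat\|\lesssim\ell\|F^\flat\|,\qquad(\K F^\flat)^\flat=0,\qquad\|\K F^\sharp\|\lesssim\ep^{1/2}\|F\| .
\end{equation}
The same bounds hold with $\tn\cdot$ on both sides. Let $\K'$ be defined like $\K$, with $\D U_0$ in place of $U_0$. By \eqref{maj}, it satisfies \eqref{K} with $\tn\cdot$ on the left. If $F$ has an output factor, that factor cancels the singularity $|\eta|^{-1}$.

Set $v=R-U_2-\K R$. By \eqref{ibp} and \eqref{err},
\begin{equation}\label{veq}
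\D v=N_2(R,R)+\cC'R-\K C_\times+E_1,\qquad \cC'R=\cC R-2\K N_2(U_0,R),
\end{equation}
with
\[
E_1=2N_2^\circ(U_0,R)-\K'R+E-\K E-\K\big(N_2(R,R)+\cC R\big).
\]
Here $N_2^\circ$ is the part of $N_2$ with $|\eta|<\ep^2$ or $|\xi|<\ep^{7/6}$. We claim that
\begin{equation}\label{E1}
\tn{E_1^\flat}\lesssim\ep^2,\qquad\tn{E_1}\lesssim\ell\ep^2+\ell\|R^\flat\| .
\end{equation}

For $\K'R$, $E$ and $\K E$ this follows from \eqref{K}. The last term of $E_1$ is $O(\ep^{-2}\ep^{5/6}\ep^{4-2\delta})$, because of the output factors. For $|\eta|<\ep^2$ we have $1\le2\ell\ep\varrho(\eta)$. So this part of $N_2^\circ$ is $O(\ell\|R^\flat\|)$, and its output lies near the carrier frequencies.

For $|\xi|<\ep^{7/6}$ we have $\om\varrho\le2\ep$. For fixed $\eta$, the variable $\kappa$ of $U_0$ then lies in a ball of radius $\ep^{1/6}$, over which $\int\alpha\lesssim\ep^{1/12}$. This part is $O(\ep^{1/12}\|R\|)$. All of these bounds are consistent with \eqref{E1}, which is thus proved.

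\emph{Step 3: the cubic and quartic terms.} We regard $\cC'R$ as a trilinear multiplier in $(U_0,U_0,R)$, and $\K C_\times$ as a quadrilinear multiplier in $U_0$. Their symbols $\mu$ satisfy $|\mu|\lesssim\jb\eta^k$ and $\varrho|\mu|\lesssim\ep^{-1/6}\jb\eta^k$, where $\eta$ is the frequency of the last input.

For outputs outside $\bigcup_j\cN_j$, Lemma \ref{trans}(2) bounds their Duhamel integrals in $\|\cdot\|$ by
\[
C\ep^{-1/6}\ep^{-5/3}\ep^{4-\delta}\lesssim\ep^2 .
\]
For outputs in $\bigcup_j\cN_j$ all frequencies are bounded. There $\tn{\K C_\times}\lesssim\ep^2$, and the corresponding part $\cC''R$ of $\cC'R$ satisfies
\begin{equation}\label{Cpp}
|\cC''R(t)|_N\le C\ep^2|R(t)|_0 ,\qquad(\cC''R)^\flat=0 .
\end{equation}

\emph{Step 4: the long waves.} The output factor gives $\tn{N_2(R,R)^\flat}\lesssim\ep^{-2+1/2+4-2\delta}\le\ep^2$. By \eqref{K}, $|v^\flat(0)|_0\lesssim\ep^2$ and $|v(0)|_N\lesssim\ell\ep^2$. So \eqref{veq}, \eqref{E1}, Step 3 and Proposition \ref{cross} give
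\begin{equation}\label{low}
\|v^\flat\|\lesssim\ep^2,\qquad\|R^\flat-v^\flat\|\lesssim\ep^{5/2-\delta},\qquad\|R^\flat\|\lesssim\ep^2 .
\end{equation}
Consequently $\|\K R\|+\tn{E_1}\lesssim\ell\ep^2$. Estimating the terms of \eqref{veq} directly, we also get
\begin{equation}\label{slow}
\|v\|\lesssim\ep^{2-\delta},\qquad\tn{\D v}\lesssim\ep^{11/6-\delta}.
\end{equation}

\emph{Step 5: the quadratic term.} We show that $\|\I N_2(R,R)\|\lesssim\ell\ep^2$. Outputs with $|\xi|\le\ep^{1/8}$ contribute $O(\ep^{-2+1/8+4-2\delta})=O(\ep^2)$. For outputs with $|\xi|>\ep^{1/8}$ we have
\[
N_2(R,R)=N_2(R^\sharp,R^\sharp)+2N_2(R^\flat,U_2+\K R)+2N_2(R^\flat-v^\flat,v)+2N_2(v^\flat,v).
\]
\begin{itemize}
\item In the first term $|\Phi|\gtrsim\ep^{3/4}$ by Lemma \ref{res}. By \eqref{ibp} and Step 1, its Duhamel integral is $O(\ep^{-3/4}\ep^{2-\delta}\ep^{1-\delta})=O(\ep^2)$.
\item The second term is $O(\ell\ep^2)$ in $\tn\cdot$, by \eqref{low} and the first bound of Proposition \ref{cross}.
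\item The third term is $O(\ep^{5/2-2\delta})$ in $\tn\cdot$.
\item In the fourth term let $\eta$ be the frequency of $v^\flat$. If $|\eta|\le\ep^{3/2}$, then $1\le2\ell\ep^{1/2}\varrho(\eta)$, and this part is $O(\ell\ep^{5/2-\delta})$ in $\tn\cdot$. Otherwise $|\Phi|\gtrsim\ep^{7/4}$. By \eqref{ibp} and \eqref{slow}, the Duhamel integral is then $O(\ep^{-7/4}\ep^{2-\delta}\ep^{11/6-\delta})=O(\ep^2)$.
\end{itemize}

\emph{Step 6: conclusion.} We have shown that
\[
\|R-U_2-\I\cC''R\|_N\lesssim\ell\ep^2 .
\]
Proposition \ref{cross} and \eqref{Cpp} give
\[
|R(t)|_N\le C\ell\ep^2+C\ep^2\int_0^t|R(t')|_N\,dt' .
\]
Gronwall's lemma yields the first assertion. It implies $\tn{\cC''R}_N\lesssim\ell\ep^2$. The second assertion now follows from the bound for $\|U_2\|_N$.
\end{proof}

Together with the energy estimate, this gives our main result.

\begin{theorem}\label{main}
There is an absolute integer $s_0$ with the following property. Let $d\in\{1,2\}$ and $N\in\mathbb N_0$. Let $\xi_j\neq0$, $j\in J$, be finitely many distinct wave vectors, and let $A_j\in C([0,T_0];H^{N+7})$ solve \eqref{DS}. Define $U_a$ and $|\cdot|_N$ as in Notation \ref{not}.

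For every $M>0$ there are $\ep_0,C>0$ such that the following holds for $0<\ep\le\ep_0$ and $1\le\ell\le|\log\ep|$. If the real initial data $U^0$ satisfy
\[
|U^0|_{H^{N+s_0}}\le M,\qquad|U^0-U_a(0)|_N\le M\ep^2,
\]
then the solution of \eqref{ww} exists on $[0,T_0/\ep^2]$, and on this interval
\[
|U(t)|_{H^{N+s_0-1}}\le C,\qquad|U(t)-U_a(t)|_{\W^N}\le C\ell\ep^2 .
\]
\end{theorem}

\begin{proof}
Put $s=N+s_0$. Proposition \ref{cons} gives $|R(0)|_N\lesssim\ep^2$.

Suppose that \eqref{boot} holds on $[0,T]$. Then $|U|_{\W^{k_0}}\lesssim\ep$. By Theorem \ref{energy}, $|U(t)|_{H^{s-1}}\le C$ on $[0,T]$, and the solution extends beyond $T$ with the same regularity. We use
\[
\sup_t|\hat U|\le|\hat U^0|+\int_0^T|\widehat{F(U)}|\,dt
\]
together with \eqref{wt}, and obtain $\|R\|_{s'}\lesssim\ep^{-3}$ for $s'=s-k-3$.

Choose $s_0$ so large that $\vartheta=k_1/(s'-N)\le\delta/10$. H\"older's inequality and Proposition \ref{apriori} give
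\[
\|R\|_{N+k_1}\le\|R\|_N^{1-\vartheta}\|R\|_{s'}^{\vartheta}\le C|\log\ep|\,\ep^{2-5\vartheta}\le\tfrac12\ep^{2-\delta}
\]
for small $\ep$. The same interpolation shows that this bound holds for $T=0$. The left-hand side is continuous in $T$, so \eqref{boot} holds up to $T=T_0/\ep^2$. Propositions \ref{apriori} and \ref{cons} now give the error estimate.
\end{proof}

On the hyperbolic time scale, the same tools show that more accurate approximations keep their accuracy, also in the uniform norm.

\begin{theorem}\label{hyp}
Let $N\ge2$, $2\le a\le3$, $T_0>0$ and $M\ge1$. Let $Z^N$ be either $H^N$ or $\W^N$, and let $s$ be large in terms of $N$. Suppose that the real function $U_{app}=U'+U''$ satisfies $\D U_{app}=N(U_{app})+\rho$ on $[0,T_0/\ep]$, and that $U'$ has its spectrum in $1/M\le|\xi|\le M$. Assume that, on this interval,
\begin{gather*}
|U'|_{\W^0}\le M\ep,\qquad|\D U'|_{\W^0}+|U''|_{\W^0}\le M\ep^2,\\
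|U^0|_{H^s}+|U'|_{H^s}+|U''|_{H^s}+|\rho|_{H^s}\le M,\\
|U^0-U_{app}(0)|_{Z^N}+\ep^{-1}|\rho|_{Z^N}\le M\ep^a .
\end{gather*}
Then, for small $\ep$, the solution with data $U^0$ exists on $[0,T_0/\ep]$ and satisfies $|U-U_{app}|_{Z^N}\le C\ep^a$.
\end{theorem}

\begin{proof}
Let $W=U-U_{app}$. Assume that $|W|_{Z^N}\le\ep^{a-1/8}$ and $|U|_{H^{s-1}}\le\ep^{-1}$ on $[0,T]$. For $s$ large, interpolation gives
\[
|W|_{Z^{N+k}}\le\ep^{a-1/4},\qquad|\rho|_{Z^{N+k}}\le\ep^{a+3/4},\qquad|W|_{\W^{N+k}}+|U''|_{\W^{N+k}}\lesssim\ep^{7/4}.
\]
So $|U|_{\W^{k_0}}\lesssim\ep$, and Theorem \ref{energy} improves the second assumption. Moreover,
\[
\D W=2N_2(U',W)-\rho+O(\ep^{a+3/2}),
\]
and $\D W=O(\ep^{a+3/4})$, in $Z^{N+k'}$ for a fixed $k'$ that is large when $k$ is.

The frequencies $|\eta|\le2M$ of $W$ contribute $O(\ep|W|_{Z^N})$ to $N_2(U',W)$. For the other frequencies $|\Phi|\gtrsim1$, and \eqref{ibp} bounds the Duhamel integral by $C\ep^{a+3/4}$. Thus
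\[
|W(t)|_{Z^N}\le C\ep^a+C\ep\int_0^t|W(t')|_{Z^N}\,dt' .
\]
Gronwall's lemma improves the first assumption, and a continuity argument concludes the proof.
\end{proof}

We close with some comments on these results.

\medskip
\noindent{\sc Remark 4.1.}
\begin{enumerate}
\item If the $A_j(0)$ are smooth enough, $U^0=U_a(0)$ is admissible in Theorem \ref{main} with $\ell=1$. Subject to the bound in $H^{N+s_0}$, one may add to it any function of size $\ep^{3-d/2}$ in $H^{N+2}$. One may also add smooth modulated waves of amplitude $\ep^2$ with nonzero wave vectors.

\item A long wave $\ep^2f(\ep X)$ with $f\in H^{N+2}$ may be added as well. For $d=2$ one can take $\ell=1$ if $\hat f$ is bounded near $0$, and $\ell=|\log\ep|^{1/2}$ in general. For $d=1$ one can take $\ell=|\log\ep|$ if $\hat f$ is bounded near $0$. So Theorem \ref{main} applies to all sufficiently smooth data of \cite[Theorem 4.2]{G} when $d=2$. It applies for $d=1$ if, in the notation of \cite{G}, $\pl_t'\psi_{00}^0$ is also integrable. We have not determined whether the factor $\ell$ is necessary for such long waves.

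\item The order $\ep^2$ cannot be improved for the approximation $U_a$. For a single nonzero wave and $U^0=U_a(0)$, the quadratic terms produce a second harmonic of exactly this order within a bounded time.

\item Theorem \ref{hyp} applies to the third-order ansatz of \cite{G} with smooth profiles, taking for $U'$ its truncated leading oscillations. That ansatz is built to cancel all terms up to order $\ep^3$ in \eqref{ww}. By \eqref{eq} and Taylor's formula, its residual is $O(\ep^{4-d/2})$ in $H^N$ and $O(\ep^4)$ in $\W^N$. For smoother data we thus recover the estimate of \cite[Theorem 4.2]{G} on $[0,T_0/\ep]$ for every $T_0$. If the initial error is $O(\ep^3)$ in $\W^N$, the error stays $O(\ep^3)$ in $L^\infty$, instead of $O(\ep^{3-d/2})$.

\item The constants depend on the wave vectors and, after rescaling, on the depth. The index $s_0$ is large, and we have not tried to optimize it. Surface tension is not covered, since Lemma \ref{res} then fails.
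\end{enumerate}

\section{Appendix}

We compute the self-interaction used in Proposition \ref{cons}. The result is the classical one of \cite{DS}. With $\G_0=\om^2$, the first terms in the expansion of $\G[\zeta]$ are (see \cite{CSS})
\begin{align*}
\G_1\psi&=-\G_0(\zeta\G_0\psi)-\nabla\cdot(\zeta\nabla\psi),\\
\G_2\psi&=\G_0(\zeta\G_0(\zeta\G_0\psi))+\tfrac12\Delta(\zeta^2\G_0\psi)+\tfrac12\G_0(\zeta^2\Delta\psi).
\end{align*}
Up to cubic terms, the second equation of \eqref{ww} reads
\[
\pl_t\psi+\zeta=-\tfrac12|\nabla\psi|^2+\tfrac12(\G_0\psi)^2-\big(\G_0(\zeta\G_0\psi)+\zeta\Delta\psi\big)\G_0\psi .
\]

We drop the index $j$ and insert $\psi=A\ee+\cc$ and $\zeta=\ii\om A\ee+\cc$, where $\ee=\ee_j$ and $\om=\om_j$. Put $\sk=|\xi|$ and $g=\om^2$. Then $g^2=\sk^2y$ and $g_2:=\om(2\xi)^2=4g/(1+y)$.

The non-oscillating parts of the quadratic terms give the sources in \eqref{mean}. The second harmonic solves
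\[
-2\ii\om\zeta_2-g_2\psi_2=\ii\om(2\sk^2-gg_2)A^2,\qquad-2\ii\om\psi_2+\zeta_2=\tfrac12(\sk^2+g^2)A^2 .
\]
Hence
\[
\zeta_2=-\frac{\sk^2(3-y)}{2y}A^2,\qquad\psi_2=\frac{\ii\sk^2(3+y^2)}{4\om y}A^2 .
\]

Leaving aside the mean flow, the coefficients of $\ee$ at third order in the two equations are
\begin{align*}
f_1&=-(\sk^2+g^2)\zeta_2\bar A-\ii\om(2\sk^2-gg_2)\psi_2\bar A+g^2(gg_2-\sk^2)|A|^2A\\
&=\sk^4\,\frac{3-2y+2y^2}{y}\,|A|^2A,\\
f_2&=(gg_2-2\sk^2)\psi_2\bar A-\ii\om g(gg_2-\sk^2)|A|^2A=-\ii\sk^4\,\frac{3-6y+5y^2}{2\om y}\,|A|^2A .
\end{align*}
The mean flow $(h,\nabla\varphi)$ adds $(\beta h+\om\,\xi\cdot\nabla\varphi)A$ to $f_1$ and $-\ii(\xi\cdot\nabla\varphi)A$ to $f_2$. The $+$ component of the total is $f_1+\ii\om f_2$, which equals $2\ii\om(-\ii\Theta A)$ with
\[
\Theta=\frac{\sk^4(9-10y+9y^2)}{4\om y}|A|^2+\frac{\beta}{2\om}h+\xi\cdot\nabla\varphi=\gamma|A|^2+b\cdot\nabla\varphi .
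\]

\end{document}
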